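\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\prob}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\FF}{\mathfrak F}
\newcommand{\PP}{\mathcal P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Differential equations for the two-time distributions\\ of the Airy$_\beta$ process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Airy$_\beta$ process is the scaling limit of the top particle of Dyson Brownian motion at inverse temperature $\beta$. For $\beta=2$ its joint distributions are governed by integrable differential equations. For other $\beta$, including the GOE and GSE matrix diffusions, differential equations were available only at a single time. We find differential equations for the two-time distribution. For every $\beta>0$, its rank one deformation solves a linear system of two PDEs, which extends the equation of Bloemendal and Vir\'ag. For every even $\beta$, we show that this deformation produces a solution of the jump conditions of a $3\times3$ Riemann-Hilbert problem for the Airy$_2$ process. It follows that the two-time distribution itself is a component of a solution of an explicit linear system of finite rank, whose coefficients are built from the matrix Painlev\'e-type functions of the case $\beta=2$.
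\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Airy$_\beta$ process
\[
\mathcal A^\beta(s),\qquad s\in\R,
\]
is the continuous stationary process that describes the edge of Dyson Brownian motion. Throughout, $\beta>0$ and $\kappa=\beta/2$. Let $\lambda_1\ge\dots\ge\lambda_N$ solve
\begin{equation}\label{eq:DBM}
\dd\lambda_i=\dd B_i+\kappa\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j}
\end{equation}
with independent standard Brownian motions $B_i$. If $\lambda(0)=0$, then
\begin{equation}\label{eq:edge}
N^{1/6}\Big(\frac{\lambda_1(t)}{\sqrt{\kappa t}}-2\sqrt N\Big)\Big|_{t=\exp(2sN^{-1/3})}\ \longrightarrow\ \mathcal A^\beta(s)
\end{equation}
in law, for the locally uniform topology. This is due to Landon \cite{Lan} for $\beta\ge1$, and to Gorin, Xu and Zhang \cite{GXZ} and Huang and Zhang \cite{HZ} in general. We take \eqref{eq:edge} as the normalization of $\mathcal A^\beta$. For $\beta=1,2,4$, the $\lambda_i$ are the eigenvalues of a real symmetric, Hermitian, or quaternion self-dual matrix Brownian motion. The process $\mathcal A^2$ is the Airy$_2$ process of Pr\"ahofer and Spohn \cite{PS}. The process $\mathcal A^1$ should not be confused with the Airy$_1$ process of flat growth; see \cite{BFP}.

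The following is known about the distributions of $\mathcal A^\beta$.
\begin{itemize}
\item The \underline{one-time} distribution is the Tracy-Widom$_\beta$ law \cite{RRV}.
\begin{itemize}
\item For $\beta=1,2,4$, Tracy and Widom \cite{TW94,TW96} expressed it through the Painlev\'e II equation.
\item For every $\beta$, Bloemendal and Vir\'ag \cite{BV} showed that its rank one deformation $F(x,w)$ solves, after rescaling,
\begin{equation}\label{eq:BV}
\kappa\,\partial_xF+\partial_w^2F+(x-w^2)\partial_wF=0 .
\end{equation}
The law is recovered as $w\to+\infty$.
\item For even $\beta$, Rumanov \cite{Rum1,Rum2} found Lax pairs for \eqref{eq:BV}. The case $\beta=6$ was studied further in \cite{GIKM,Li,IP}.
\end{itemize}
\item For $\beta=2$, the \underline{multi-time} distributions are Fredholm determinants \cite{PS,Joh}. They satisfy the matrix ODE system of Tracy and Widom \cite{TW03} and, for two times, the PDE of Adler and van Moerbeke \cite{AvM}. Bertola and Cafasso \cite{BC} attached a Riemann-Hilbert problem (RHP) to them.
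\item For $\beta\ne2$, the multi-time distributions are determined by the moment formulas of \cite{GXZ}, which are series of expectations over Brownian paths, and by the infinite-dimensional stochastic equation of \cite{HZ}.
\end{itemize}
As far as we know, no differential equation has been found for a joint distribution at two times for any $\beta\neq2$. No determinantal or Pfaffian formula is available, even for $\beta=1,4$.

This paper provides such equations. We study
\begin{equation}\label{eq:FF}
\FF(x_1,x_2,\sigma)=\prob\Big(\mathcal A^\beta(0)\le\kappa^{-2/3}x_1,\ \ \mathcal A^\beta(\kappa^{-1/3}\sigma)\le\kappa^{-2/3}x_2\Big)
\end{equation}
on $\PP=\R^2\times(0,\infty)$. It is continuous, since the Tracy-Widom$_\beta$ law has no atoms. We prove the following.
\begin{enumerate}
\item For every $\beta>0$, the rank one deformation of $\FF$ solves a closed linear system that extends \eqref{eq:BV}.
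\item For every even $\beta$, the function $\FF$ is one of $3\beta-5$ unknowns in an explicit first order linear system on $\PP$. The coefficients come from one $3\times3$ RHP, the same for all $\beta$.
\item The system in 2 has finite rank. In particular, $\FF$ is real analytic and satisfies a linear ODE along every line.
\end{enumerate}

Items 2 and 3 rest on an idea taken from the work of Baik, Prokhorov and Silva \cite{BPS} on the KPZ fixed point. They recast a multi-point formula so that each point enters through its own diagonal factor $e^{\mathsf t_kw^3+\mathsf y_kw^2+\mathsf x_kw}$, which conjugates a constant jump matrix. Differentiation in $w$ and in the parameters then preserves the jump conditions, and the dressing method turns this into polynomial identities. They call the underlying operators strongly cubic integrable.

In \cite{BPS} the jump conditions come from a Fredholm determinant. For $\beta\neq2$ there is no determinant to start from. Our main observation is that, when $\beta$ is even, the jump conditions of $\beta=2$ survive nonetheless. Only the growth at infinity changes, and by a power that does not depend on $N$. We can therefore dress a third order operator obtained from item 1.

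\section{Statement of main results}

We first give the equations that hold for all $\beta$. We then introduce the RHP and state the results for even $\beta$.

\subsection{A linear system for every $\beta$}

For $N\ge2$, start \eqref{eq:DBM} with one particle at $z$ and the others at $0$, and set
\[
F_N=\prob\big(\lambda_1(1)\le a,\ \lambda_1(t)\le b\big).
\]
We regard $F_N$ either as a function of $(z,a,b,t)$ or as a function of $(w,x_1,x_2,\sigma)\in\R\times\PP$, where
\begin{equation}\label{eq:scaling}
\begin{gathered}
\nu=\kappa(N-1),\qquad \epsilon=\nu^{-1/3},\qquad t=e^{2\epsilon\sigma},\\
z=\sqrt\nu\,(1-\epsilon w),\qquad a=\sqrt\nu\,(2+\epsilon^2x_1),\qquad b=\sqrt{\nu t}\,(2+\epsilon^2x_2).
\end{gathered}
\end{equation}
By \eqref{eq:edge}, $F_N|_{z=0}\to\FF$. Since $0\le F_N\le1$, the sequence $F_N$ has weak-$*$ limit points in $L^\infty(\R\times\PP)$. Define
\begin{equation}\label{eq:theta}
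\theta_1=\frac{w^3}3-x_1w,\qquad \theta_2=\frac{w^3}3+\sigma w^2+(\sigma^2-x_2)w,
\end{equation}
and $D_k=\partial_w-\theta_k'(w)$. Explicitly,
\[
D_1=\partial_w+x_1-w^2,\qquad D_2=\partial_w+x_2-(w+\sigma)^2 .
\]

\begin{thm}[Linear system]\label{thm:all}
Let $\beta>0$, and let $F$ be any limit point of $F_N$.
\begin{enumerate}[(a)]
\item $F$ has a version that is nondecreasing in $w$, with $F\to\FF$ as $w\to+\infty$ and $F\to0$ as $w\to-\infty$.
\item There is a measure $G$ with $0\le G\le\partial_wF$ such that, in the sense of distributions,
\begin{align}
\kappa\,\partial_{x_1}F+D_1(\partial_wF-G)&=0,\label{eq:I}\\
D_1\big(\kappa\,\partial_{x_2}F+D_2G\big)&=2\kappa\sigma\,(\partial_\sigma F-G).\label{eq:II}
\end{align}
\end{enumerate}
\end{thm}

Exact versions of these equations hold at finite $N$; see Proposition~\ref{prop:finiteN}.

\subsection{A Riemann-Hilbert problem}

Let $\Gamma_1,\Gamma_2,\Gamma_3$ be the lines $\re w=-\sigma-2$, $\re w=-\sigma-1$ and $\re w=1$. They are oriented upward, so the $+$ side is on the left. Let $\sE_{ij}$ be the $3\times3$ matrix units. We look for a $3\times3$ matrix function $\Phi$ with the following properties.
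\begin{enumerate}[label={\bfseries RHP (\alph*):},leftmargin=*]
\item $\Phi$ is analytic off the three lines and has continuous boundary values.
\item $\Psi=\Phi\diag(e^{\theta_1},e^{\theta_2},1)$ satisfies $\Psi_+=\Psi_-\mathsf J_k$ on $\Gamma_k$, where
\[
\mathsf J_1=I+\sE_{21},\qquad \mathsf J_2=I+\sE_{32},\qquad \mathsf J_3=I-\sE_{13}-\sE_{23}.
\]
\item $\Phi(w)\sim I+\sum_{j\ge1}\Phi_jw^{-j}$ uniformly as $w\to\infty$.
\end{enumerate}
This is the RHP of a strongly cubic integrable operator in the sense of \cite[Definition 2.1]{BPS}, with $\mathsf t=(\frac13,\frac13)$, $\mathsf y=(0,\sigma)$ and $\mathsf x=(-x_1,\sigma^2-x_2)$. It does not involve $\beta$. The next statement is a variant of results in \cite{BC,BPS}.

\begin{prop}\label{prop:RHP}
The RHP has a unique solution at every point of $\PP$, and the $\Phi_j$ are real analytic on $\PP$. For $k=1,2$, put
\[
P_k=w\sE_{kk}+[\Phi_1,\sE_{kk}],\qquad Q_k=wP_k+\partial_{x_k}\Phi_1,
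\]
and put
\[
L=Q_2+2\sigma P_2,\qquad M=Q_1+L-x_1\sE_{11}+(\sigma^2-x_2)\sE_{22}.
\]
Then
\begin{equation}\label{eq:Lax}
\partial_{x_k}\Psi=-P_k\Psi,\qquad \partial_\sigma\Psi=L\Psi,\qquad \partial_w\Psi=M\Psi .
\end{equation}
\end{prop}

By \cite[Corollary 2.8 and Subsection 3.3]{BPS}, the blocks of $\Phi_1$ solve the Tracy-Widom ODE system for the Airy$_2$ process, up to an elementary change of variables.

\subsection{A system of finite rank for even $\beta$}

On row vectors $r$ whose three entries are polynomials in $w$, define
\[
\nabla_{x_k}r=\partial_{x_k}r-rP_k,\qquad \nabla_\sigma r=\partial_\sigma r+rL,\qquad \nabla_wr=\partial_wr+rM,\qquad \nabla^{(k)}=\nabla_w-\theta_k'.
\]
Consider the equation
\begin{equation}\label{eq:main}
\kappa\Big(\nabla^{(2)}\nabla_{x_1}+\nabla^{(1)}\nabla_{x_2}-2\sigma\nabla_\sigma\Big)r
+\nabla^{(2)}\Big(\nabla_w\nabla^{(1)}+\beta w\Big)r=0
\end{equation}
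for a row of the form
\begin{equation}\label{eq:r}
r(w)=(0,0,f)\,w^{\beta-2}+\sum_{j=0}^{\beta-3}r_jw^j .
\end{equation}
Collecting powers of $w$ turns \eqref{eq:main} into finitely many first order linear PDEs on $\PP$. The unknowns are $f$ and the entries of the $r_j$, and there are $d=3\beta-5$ of them. For the GSE diffusion, $d=7$.

\begin{thm}[Even $\beta$]\label{thm:even}
Let $\beta$ be an even positive integer. Then \eqref{eq:main} has a real analytic solution of the form \eqref{eq:r} with
\[
f=\FF .
\]
For every limit point $F$ of $F_N$, this solution can be chosen so that $(-D_1)^{\kappa-1}F$ is the third entry of $r\Phi$ for $w>1$.
\end{thm}

\begin{thm}[Finite rank]\label{thm:rank}
Let $\beta$ be an even positive integer. Near every point of $\PP$, the system \eqref{eq:main}--\eqref{eq:r} expresses all derivatives of order $d$ of the unknowns as linear combinations of derivatives of lower order. The coefficients are regular near the point, and they are rational functions of $x_1,x_2,\sigma$ and of the entries of $\Phi_1$ and its derivatives. Every distributional solution is real analytic, and it is determined by its derivatives of order less than $d$ at any one point. In particular, the space of solutions is finite-dimensional.
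\end{thm}

\begin{cor}\label{cor:ODE}
For even $\beta$, the function $\FF$ is real analytic on $\PP$. Along every line segment in $\PP$ it satisfies a nontrivial linear homogeneous ODE, whose coefficients are polynomials in $x_1,x_2,\sigma$ and in the entries of $\Phi_1$ and its derivatives.
\end{cor}

\subsection{Organization of the rest of the paper}

Section~\ref{sec:disc} relates these equations to known ones. Theorem~\ref{thm:all} is proved in Section~\ref{sec:derive}. Section~\ref{sec:RHP} treats the RHP and proves Proposition~\ref{prop:RHP} and Theorem~\ref{thm:rank}. Section~\ref{sec:integrals} contains the central step for even $\beta$, which reduces the dependence of $F_N$ on $z$ to a double Gaussian integral. In Section~\ref{sec:limit} we read this formula as a solution of the jump conditions, let $N\to\infty$, and prove Theorem~\ref{thm:even} and Corollary~\ref{cor:ODE}.

\section{Discussion and comparison with earlier work}\label{sec:disc}

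\subsection{One-time reductions}

If $F$ does not depend on $x_2,\sigma$ and $G=0$, then \eqref{eq:II} is empty and \eqref{eq:I} is \eqref{eq:BV}. If instead $F$ is a solution of \eqref{eq:BV} in the variables $(x_2,w+\sigma)$, then both equations hold with $G=\partial_wF$. Thus $G$ may be viewed as the part of $\partial_wF$ that is due to the second time.

For \eqref{eq:BV}, solutions that are polynomial combinations of the Painlev\'e II wave functions appear in \cite{BV} for $\beta=2,4$ and in \cite{GIKM,Li} for $\beta=6$. These are the closest precedents for the form $r\Phi$ in Theorem~\ref{thm:even}. There the form is an ansatz, to be confirmed by the uniqueness theorem for \eqref{eq:BV}. Here it is derived from the model at finite $N$.

\subsection{The case $\beta=2$}

When $\beta=2$ we have $r=(0,0,\FF)$, and Theorem~\ref{thm:rank} expresses the first derivatives of $\log\FF$ through $\Phi_1$. For instance, the coefficient of $w^2$ in the third entry of \eqref{eq:dress} below gives
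\[
(\partial_{x_1}+\partial_{x_2})\log\FF=-(\Phi_1)_{33},
\]
in agreement with \cite[Proposition 2.10]{BPS}. For larger even $\beta$, such rank one formulas are replaced by the system \eqref{eq:main}, over the same function $\Phi_1$.

\subsection{What is not proved}

We do not prove a uniqueness theorem for \eqref{eq:I}--\eqref{eq:II}, nor that $F_N$ has only one limit point. For even $\beta$, Theorem~\ref{thm:rank} determines $\FF$ up to finitely many constants, but we do not show that conditions at infinity fix these constants. For $\beta$ that is not even, and in particular for $\beta=1$, our result is Theorem~\ref{thm:all} only. We do not treat three or more times.

\section{Derivation of the linear system}\label{sec:derive}

\subsection{A review of Dunkl kernels}

In this section and in Section~\ref{sec:integrals}, $\partial_i=\partial/\partial\lambda_i$, and $s_{ij}$ exchanges $\lambda_i$ and $\lambda_j$. An inequality $\lambda\le a$ refers to all coordinates. Set
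\[
\Delta(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j),\qquad T_i=\partial_i+\kappa\sum_{j\ne i}\frac{1-s_{ij}}{\lambda_i-\lambda_j}.
\]
We use the following facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item The Dunkl kernel $E(\lambda,\mu)=E(\mu,\lambda)$ is entire. It satisfies $E(c\lambda,\mu)=E(\lambda,c\mu)$ and $T_iE(\cdot,\mu)=\mu_iE(\cdot,\mu)$. For real $\mu$, we have $E(\lambda,\mu)=\int e^{\lambda\cdot v}m_\mu(\dd v)$ with a probability measure $m_\mu$ on $\{|v|\le|\mu|\}$. The average $J=J_\kappa$ of $E$ over the permutations of $\mu$ is also symmetric in $\lambda$. See \cite{Ros}.
\item Equation \eqref{eq:DBM} has a unique strong solution from every starting point $\lambda$. The unordered configuration at time $\tau$ has density $c_\tau e^{-(\lambda\cdot\lambda+\mu\cdot\mu)/2\tau}J(\lambda/\tau,\mu)|\Delta(\mu)|^{2\kappa}$. See \cite{CL,RV}.
\item $J(ze_1,\lambda)=\mathbb E\,e^{z\,\omega\cdot\lambda}$, where $e_1=(1,0,\dots,0)$ and $\omega$ is a Dirichlet$(\kappa,\dots,\kappa)$ vector. See \cite{For}.
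\item In the tridiagonal models of \cite{DE}, the $(1,1)$ entry is $\omega\cdot\lambda$, with $\omega$ as above and independent of the eigenvalues $\lambda$. For the eigenvalue density proportional to $|\Delta|^{2\kappa}e^{-|\lambda|^2/2}$, this entry is standard normal and independent of the other entries. For the density proportional to $|\Delta|^{2\kappa}e^{-\sum\lambda_i}$ on $\R_+^N$, it is Gamma$(\nu+1)$.
\item With $T$ taken at the parameter $\kappa$, the function $\Delta(T)J_\kappa(\lambda,\mu)$ is a nonzero constant multiple of $\Delta(\lambda)\Delta(\mu)^2J_{\kappa+1}(\lambda,\mu)$. Also, $\Delta(\lambda)\Delta(\mu)J_1$ is a constant multiple of $\det(e^{\lambda_i\mu_j})$. See \cite{Op}.
\end{enumerate}

\subsection{Equations at finite $N$}

Put $\tau=t-1$. Let $g(\lambda)$ be the probability that the process started from $\lambda$ lies below $b$ at time $\tau$. The last identity of the next lemma is a system of the type studied by Muirhead \cite{Mui}.

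\begin{lem}\label{lem:g}
The function $g$ is symmetric and entire. For real $\lambda$ and $v$,
\begin{equation}\label{eq:g}
|g(\lambda+\ii v)|\le e^{|v|^2/2\tau}g(\lambda),\qquad \partial_ig\le0,\qquad \tau T_i\partial_ig=(b-\lambda_i)\partial_ig .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal K=c_\tau e^{-(\lambda\cdot\lambda+\mu\cdot\mu)/2\tau}E(\lambda/\tau,\mu)$, so that $g=\int_{\mu\le b}\mathcal K\,|\Delta(\mu)|^{2\kappa}\dd\mu$. Analyticity and the first bound follow from (F1). Also by (F1),
\[
\tau T_i^\lambda\mathcal K=(\mu_i-\lambda_i)\mathcal K=-\tau T_i^\mu\mathcal K .
\]
The domain $\{\mu\le b\}$ is symmetric, so $(T_i^\mu\mathcal K)|\Delta|^{2\kappa}$ and $\partial_{\mu_i}(\mathcal K|\Delta|^{2\kappa})$ have the same integral over it. Hence $\partial_ig=T_ig$ is minus the integral of $\mathcal K|\Delta|^{2\kappa}$ over the face $\mu_i=b$. This gives the sign. Applying $\tau T_i^\lambda$ under this integral gives the last identity.
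\end{proof}

By \eqref{eq:g} and Cauchy's estimates, every derivative of $g$ is bounded on $\R^N$. Since $g$ depends only on the numbers $(\lambda_i-b)/\sqrt\tau$,
\begin{equation}\label{eq:ginv}
\sum_i\partial_ig=-\partial_bg,\qquad \sum_i(\lambda_i-b)\partial_ig=-2\tau\partial_tg .
\end{equation}

Let $\rho$ be the probability density proportional to $|\Delta|^{2\kappa}e^{-|\lambda|^2/2}$, and write $\langle f\rangle=\int_{\lambda\le a}f\rho\,\dd\lambda$. By (F2),
\[
F_N=e^{-z^2/2}\big\langle J(ze_1,\cdot)\,g\big\rangle .
\]
Define
\[
K_N=-e^{-z^2/2}\Big\langle\sum_i\partial_iJ(ze_1,\cdot)\,\partial_ig\Big\rangle .
\]
Both functions are entire in $z$. Set $n=\kappa N$ and
\[
X_1=\partial_z+\frac{n-1}z+z-a,\qquad X_2=\partial_z+\frac{n-1}z+\frac{z-b}t .
\]
The proof of the next result is an integration by parts, in the spirit of the loop equations for $\beta$-deformed two-matrix models \cite{BEMP}.

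\begin{prop}\label{prop:finiteN}
Let $n>3$. For $z>0$ we have $0\le K_N\le-z\partial_zF_N$, and
\begin{align}
X_1\big(-z\partial_zF_N-K_N\big)&=\kappa\,\partial_aF_N,\label{eq:IN}\\
X_1\big(X_2K_N-\kappa\,\partial_bF_N\big)&=\frac{\kappa\tau}t\big((2t\partial_t+b\partial_b)F_N-K_N\big).\label{eq:IIN}
\end{align}
\end{prop}

\begin{proof}
For $x>a$, put
\[
O=\prod_i(x-\lambda_i)^{-\kappa},\qquad u_i=\frac1{x-\lambda_i},\qquad v_i=(\lambda_i-a)u_i=(x-a)u_i-1 .
\]
Write $N$ independent Gamma$(\kappa)$ variables as $z\omega$, where $z$ is their sum. Then (F3) gives
$O=\Gamma(n)^{-1}\int_0^\infty e^{-zx}z^{n-1}J(ze_1,\lambda)\,\dd z$. Note also that $\partial_iO=\kappa u_iO$. Hence
\begin{equation}\label{eq:AV}
A=\langle Og\rangle\qquad\text{and}\qquad V=-\kappa\Big\langle O\sum_iu_i\partial_ig\Big\rangle
\end{equation}
are the images of $F_N$ and $K_N$ under the injective transform
\begin{equation}\label{eq:transform}
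h\longmapsto\frac1{\Gamma(n)}\int_0^\infty e^{-zx+z^2/2}z^{n-1}h(z)\,\dd z .
\end{equation}

Let $f_i=g$ for all $i$, or $f_i=\partial_ig$ for all $i$. In both cases $s_{ij}f_i=f_j$. Since $v_i$ vanishes at $\lambda_i=a$, the integral of $\sum_i\partial_i(v_if_iO\rho)$ over $\{\lambda\le a\}$ is zero. We have $\partial_iv_i=(x-a)u_i^2$, and
\[
\sum_iv_i\partial_if_i+2\kappa\sum_{i\ne j}\frac{v_if_i}{\lambda_i-\lambda_j}
=\sum_iv_iT_if_i+\kappa\sum_{i\ne j}f_i\,\frac{v_i-v_j}{\lambda_i-\lambda_j},
\qquad \frac{v_i-v_j}{\lambda_i-\lambda_j}=(x-a)u_iu_j .
\]
Using also $\partial_x(Ou_i)=-Ou_i(u_i+\kappa\sum_ju_j)$, we obtain
\begin{equation}\label{eq:loop}
\big((x-a)\partial_x+\kappa\big)\Big\langle O\sum_iu_if_i\Big\rangle=\Big\langle O\sum_iv_i(T_if_i-\lambda_if_i)\Big\rangle .
\end{equation}

First take $f_i=g$. Then $\langle O\sum u_ig\rangle=-\partial_xA/\kappa$ and $v_i\lambda_i=x(x-a)u_i-(x-a)-\lambda_i$. Translating all variables shows that $\langle Og\sum\lambda_i\rangle=-(\partial_x+\partial_a+\partial_b)A$. With \eqref{eq:ginv}, equation \eqref{eq:loop} becomes
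\begin{equation}\label{eq:x1}
(x-a)\big(\partial_x^2A+x\partial_xA+nA-V\big)=\kappa\,\partial_aA .
\end{equation}
Next take $f_i=\partial_ig$. By \eqref{eq:g}, $\tau(T_if_i-\lambda_if_i)=(b-t\lambda_i)f_i$. Moreover, $v_i(b-t\lambda_i)=(b-tx)v_i+t(\lambda_i-a)$. With \eqref{eq:ginv}, equation \eqref{eq:loop} becomes
\begin{equation}\label{eq:x2}
(x-a)\big(\tau\partial_xV+(tx-b)V-\kappa t\,\partial_bA\big)=\kappa\tau\big((2t\partial_t+b\partial_b)A-V\big).
\end{equation}

Under \eqref{eq:transform}, $\partial_x$ corresponds to multiplication by $-z$, and multiplication by $x$ corresponds to $\partial_z+z+(n-1)/z$. There are no boundary terms because $n>3$. Thus the operators $x-a$, $\ \partial_x^2+x\partial_x+n$ and $\tau\partial_x+tx-b$ correspond to $X_1$, $-z\partial_z$ and $tX_2$. So \eqref{eq:x1} and \eqref{eq:x2} give \eqref{eq:IN} and \eqref{eq:IIN}.

We have $K_N\ge0$ because $\partial_ig\le0$, while $\partial_iJ(ze_1,\cdot)\ge0$ by (F3). Finally, \eqref{eq:IN} and $\partial_aF_N\ge0$ show that $z^{n-1}e^{(z-a)^2/2}(-z\partial_zF_N-K_N)$ is nondecreasing in $z$. It vanishes at $z=0$, which gives the upper bound.
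\end{proof}

\subsection{The edge limit: proof of Theorem~\ref{thm:all}}

Put $G_N=\epsilon K_N$ and $D_k^N=-\epsilon^{-1/2}X_k$. By \eqref{eq:scaling},
\[
\partial_z=-\epsilon^{1/2}\partial_w,\qquad \partial_a=\epsilon^{-1/2}\partial_{x_1},\qquad \partial_b=(\epsilon t)^{-1/2}\partial_{x_2},\qquad 2t\partial_t+b\partial_b=\epsilon^{-1}\partial_\sigma .
\]
The coefficients of $D_k^N$ converge to those of $D_k$, locally uniformly with all derivatives. For $w<1/\epsilon$, Proposition~\ref{prop:finiteN} says that $0\le G_N\le(1-\epsilon w)\partial_wF_N$ and
\begin{align*}
\kappa\,\partial_{x_1}F_N+D_1^N\big((1-\epsilon w)\partial_wF_N-G_N\big)&=0,\\
D_1^N\big(\kappa t^{-1/2}\partial_{x_2}F_N+D_2^NG_N\big)&=\frac{\kappa\tau}{\epsilon t}\,(\partial_\sigma F_N-G_N).
\end{align*}
The inequalities bound $G_N$ in $L^1_{\rm loc}$. Along a subsequence with $F_N\to F$, we may therefore assume that $G_N$ converges vaguely to a measure $G$. Since $\tau/(\epsilon t)\to2\sigma$, part (b) follows, and so does the monotonicity in (a).

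For the limits in (a), let $\lambda$ and $\tilde\lambda$ solve \eqref{eq:DBM} with the same noise, started from $0$ and from $ze_1$ with $z>0$. The difference $\delta=\lambda-\tilde\lambda$ is absolutely continuous, and
\[
\frac{\dd}{\dd t}\,\frac12\sum_i(\delta_i^+)^2=-\kappa\sum_{i<j}\frac{(\delta_i^+-\delta_j^+)(\delta_i-\delta_j)}{(\lambda_i-\lambda_j)(\tilde\lambda_i-\tilde\lambda_j)}\le0 .
\]
Hence $\lambda_1\le\tilde\lambda_1$ at all times. So $F_N|_{z=0}-F_N$ is nonnegative, and it is at most the sum of the corresponding differences of the two one-time probabilities.

By (F2)--(F4), $\tilde\lambda(1)$ is distributed as the spectrum of the Gaussian tridiagonal matrix with $z$ added to its $(1,1)$ entry. By \cite[Theorems 1.5 and 1.7]{BV}, $\prob(\tilde\lambda_1(1)\le a)$ converges to a function $F^{\rm BV}(x_1,w)$. This function tends to $0$ as $w\to-\infty$, and its limit $F^{\rm BV}(x_1,\infty)$ as $w\to+\infty$ equals $\lim_N\prob(\lambda_1(1)\le a)$. Brownian scaling gives the same at time $t$, with $(x_2,w+\sigma)$ in place of $(x_1,w)$. Thus, almost everywhere, $F\le F^{\rm BV}(x_1,w)$ and
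\[
0\le\FF-F\le F^{\rm BV}(x_1,\infty)-F^{\rm BV}(x_1,w)+F^{\rm BV}(x_2,\infty)-F^{\rm BV}(x_2,w+\sigma).
\]
This proves (a). \qed

\section{The cubic integrable operator and dressing}\label{sec:RHP}

\subsection{Solvability and Lax equations: proof of Proposition~\ref{prop:RHP}}

Let $C_km(w)=\frac1{2\pi\ii}\int_{\Gamma_k}\frac{m(v)}{v-w}\,\dd v$, and let $\pi$ be a polynomial row. The row $\phi$ with entries $\phi_k=\pi_k+C_km_k$ has the same jumps as $\Phi$ exactly when
\begin{equation}\label{eq:inteq}
m_1=e^{\theta_2-\theta_1}\phi_2\ \text{ on }\Gamma_1,\qquad
m_2=e^{-\theta_2}\phi_3\ \text{ on }\Gamma_2,\qquad
m_3=-e^{\theta_1}\phi_1-e^{\theta_2}\phi_2\ \text{ on }\Gamma_3 .
\end{equation}
We write this as $(1-\sH)m=m^\pi$ in $L^2(\Gamma_1\cup\Gamma_2\cup\Gamma_3)$. Up to transposition and a scalar conjugation, $\sH$ is the integrable operator \cite{IIKS,BPS} of the RHP. The four exponentials in \eqref{eq:inteq} have Gaussian decay on their lines. A Cauchy integral from one line to a parallel line is a Fourier multiplier with exponential decay. Hence $\sH$ is trace class; see \cite[Chapter 4]{Sim}.

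To compute $\det(1-\sH)$, write functions on vertical lines as $\int_\R e^{ws}\hat m(s)\,\dd s$. Let $\chi_\pm$ be multiplication of $\hat m$ by the indicator of $\pm s>0$. Then $C_k$ acts as $\chi_+$ to the left of $\Gamma_k$ and as $-\chi_-$ to its right. The block of $\sH$ on $\Gamma_1\cup\Gamma_2$ is nilpotent. Eliminating $m_1$ and $m_2$ gives $\det(1-\sH)=\det(1-\mathsf K)$ with
\[
\mathsf K=\chi_+\big(e^{\theta_2}\chi_-e^{-\theta_2}+e^{\theta_1}\chi_-e^{\theta_2-\theta_1}\chi_+e^{-\theta_2}\big)\chi_+ .
\]
Adding the constant $\sigma^3/3-\sigma x_2$ to $\theta_2$ does not change $\mathsf K$. After this change, $e^{\theta_1}$ and $e^{\pm\theta_2}$ act by convolution with $\ai(x_1+s)$ and $e^{\sigma s}\ai(x_2\pm s)$, and $e^{\theta_2-\theta_1}$ acts by convolution with a Gaussian. Let
\[
W(v,v')=\frac1{\sqrt{4\pi\sigma}}\exp\Big(-\frac{(v-v')^2}{4\sigma}-\frac{\sigma(v+v')}2+\frac{\sigma^3}{12}\Big)
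\]
be the kernel of $e^{\sigma(\partial_v^2-v)}$. It satisfies $\int_\R\ai(s+v)W(v,v')\,\dd v=e^{\sigma s}\ai(s+v')$. We find, for $s,s'>0$,
\[
\mathsf K(s,s')=e^{-\sigma s'}\iint_{\R^2}\ai(s+v)\,W(v,v')\ai(v'+s')\,\big(1-\mathbf 1_{v\le x_1}\mathbf 1_{v'\le x_2}\big)\,\dd v\,\dd v' .
\]
The path-integral formula for the Airy$_2$ process \cite{PS,BCR} states that
\[
\det(1-\mathsf K)=\prob\big(\mathcal A^2(0)\le x_1,\ \mathcal A^2(\sigma)\le x_2\big).
\]
This is positive, because $\sup_s(\mathcal A^2(s)-s^2)$ has a rescaled GOE Tracy-Widom law \cite{Joh}, whose distribution function is positive. So $1-\sH$ is invertible.

Taking for $\pi$ the rows of $I$ produces $\Phi$. By \eqref{eq:inteq}, the densities $m_k$ are analytic with Gaussian decay in strips around the lines. This gives the uniform expansion RHP (c). Liouville's theorem gives $\det\Phi=1$ and uniqueness.

Locally in $\PP$ the lines can be kept fixed, and then $\sH$ and $\Phi$ are real analytic in the parameters. Let $\partial$ be any of $\partial_{x_1},\partial_{x_2},\partial_\sigma,\partial_w$. As in \cite[Subsection 4.2]{BPS}, $(\partial\Psi)\Psi^{-1}$ has no jumps, so it is the polynomial part of $\sum_k(\partial\theta_k)\Phi\sE_{kk}\Phi^{-1}$. The polynomial part of $w\Phi\sE_{kk}\Phi^{-1}$ is $P_k$. Therefore $(\partial_{x_k}\Phi)\Phi^{-1}=w\Phi\sE_{kk}\Phi^{-1}-P_k$, and it follows that the polynomial part of $w^2\Phi\sE_{kk}\Phi^{-1}$ is $Q_k$. Now \eqref{eq:theta} gives \eqref{eq:Lax}. \qed

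\subsection{Solutions of polynomial growth}

For a polynomial row $\pi$, let $\phi[\pi]$ be the solution of \eqref{eq:inteq}. By uniqueness,
\begin{equation}\label{eq:rpi}
\phi[\pi]=r\Phi,\qquad\text{where $r$ is the polynomial part of }\pi\Phi^{-1}.
\end{equation}
Let $\psi=r\Psi$. Since the jumps are constant, the restriction of $\psi$ to the left of $\Gamma_1$ extends to an entire row $(h_1,h_2,h_3)$. The jump conditions say exactly that
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
 & k=1 & k=2 & k=3\\ \hline
\psi_k\text{ on the $+$ side of }\Gamma_k & h_1 & h_2 & h_3\\
\psi_k\text{ on the $-$ side of }\Gamma_k & h_1-h_2 & h_2-h_3 & h_1
\end{array}
\end{equation}

\begin{lem}\label{lem:inj}
Let $r\ne0$ be a polynomial row. Then $h_1$ is not of the form $ce^{\vartheta}$ with $c\in\C$ and $\vartheta$ a polynomial. In particular, $(r\Phi)_3$ does not vanish identically on any interval in $(1,\infty)$.
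\end{lem}

\begin{proof}
The row $\phi=r\Phi$ has polynomial growth. Suppose that $h_1=ce^\vartheta$ with $c\ne0$. By \eqref{eq:table}, $e^\vartheta$ has polynomial growth to the right of $\Gamma_3$, and $e^{\vartheta-\theta_1}$ has polynomial growth to the left of $\Gamma_1$. So both $\vartheta$ and $\vartheta-\theta_1$ have degree at most one, which is impossible.

Suppose that $h_1=0$. To the right of $\Gamma_1$, the function $\phi_1$ is analytic and of polynomial growth. Its boundary values $-e^{\theta_2-\theta_1}\phi_2$ have Gaussian decay. Such a function is zero, because a nonzero bounded analytic function in a half-plane has a finite logarithmic integral. Hence $h_2=0$. The same argument for $\phi_2$ on $\Gamma_2$ gives $h_3=0$. Thus $r=0$, a contradiction.
\end{proof}

Define the scalar operator
\begin{equation}\label{eq:L}
\mathcal L=\kappa\big(D_2\partial_{x_1}+D_1\partial_{x_2}-2\sigma\partial_\sigma\big)+D_2\big(\partial_wD_1+2\kappa w\big).
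\end{equation}
By \eqref{eq:Lax}, $\partial(r\Psi)=(\nabla r)\Psi$ for each of the four derivatives. Consequently,
\begin{equation}\label{eq:dress}
\mathcal L(r\Psi)=r^\sharp\,\Psi,\qquad\text{where $r^\sharp$ is the left-hand side of \eqref{eq:main}.}
\end{equation}

\subsection{Finite rank: proof of Theorem~\ref{thm:rank}}

Fix a point of $\PP$. For $\eta\in\C^3$, the principal symbol of \eqref{eq:main} is the linear map
\[
\Sigma(\eta)\colon r\longmapsto\kappa\big(\eta_1\nabla^{(2)}+\eta_2\nabla^{(1)}-2\sigma\eta_3\big)r
\]
on the $d$-dimensional space of rows \eqref{eq:r}. We claim that it is injective for $\eta\ne0$. If $\Sigma(\eta)r=0$, then $h_1$ is annihilated by
\[
\eta_1D_2+\eta_2D_1-2\sigma\eta_3=(\eta_1+\eta_2)\partial_w-(\eta_1\theta_2'+\eta_2\theta_1'+2\sigma\eta_3).
\]
This operator is nonzero, because $\theta_2'-\theta_1'$ has degree exactly one. So $h_1$ is zero or the exponential of a polynomial, and $r=0$ by Lemma~\ref{lem:inj}.

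The images of the maps $\Sigma(\eta)$ form an algebraic cone of dimension at most $d+2$. The kernel of a generic linear map into $\C^{d+2}$ meets this cone only at $0$. We can thus form $d+2$ constant linear combinations of the equations whose symbol $\Sigma_0(\eta)$ is still injective for all $\eta\ne0$.

Now $\Sigma_0$ is a $(d+2)\times d$ matrix of linear forms in three variables, and its maximal minors have no common zero other than $0$. The Eagon-Northcott complex \cite{EN} is then a minimal free resolution of the ideal they generate. In particular, these $\binom{d+2}2$ minors are linearly independent. They therefore form a basis of the forms of degree $d$ in $\eta$, and they continue to do so at nearby points of $\PP$.

By Cramer's rule, for each monomial $\eta^\alpha$ of degree $d$ there is a matrix $\Sigma_\alpha(\eta)$ of forms of degree $d-1$ such that $\Sigma_\alpha\Sigma_0=\eta^\alpha I_d$. Its coefficients are rational in those of $\Sigma_0$ and regular near the point. Applying $\Sigma_\alpha(\partial)$ to the $d+2$ equations expresses $\partial^\alpha$ of each unknown through derivatives of lower order.

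Hence the vector $u$ of all derivatives of order less than $d$ satisfies, locally,
\begin{equation}\label{eq:Pfaff}
\partial_{x_1}u=A_1u,\qquad \partial_{x_2}u=A_2u,\qquad \partial_\sigma u=A_3u,
\end{equation}
with real analytic matrices $A_j$ of the stated form. Differentiating once more and adding gives an elliptic system with analytic coefficients. So every distributional solution is real analytic. If $u$ vanishes at a point, then \eqref{eq:Pfaff} shows that it vanishes nearby, and hence on all of $\PP$. \qed

\section{A class of multiple integrals for even $\beta$}\label{sec:integrals}

In this section $\kappa$ is a positive integer, and $N\ge2$, $a$, $b$, $t$ are fixed. Constants may depend on them. Let $\gamma_s(x)=(2\pi s)^{-1/2}e^{-x^2/2s}$. Our goal is the following formula.

\begin{prop}\label{prop:structure}
There are polynomials $p$ and $q$ with $\deg p\le\nu+2\kappa-2$ and $\deg q\le2\kappa-3$ such that
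\begin{equation}\label{eq:structure}
(\partial_z+z-a)^{\kappa-1}\big[z^{n-1}F_N\big]=\int_{-\infty}^a\gamma_1(z-x)S(x)\,\dd x,
\end{equation}
where
\begin{equation}\label{eq:S}
S(x)=\int_{-\infty}^b\gamma_\tau(x-y)p(y)\,\dd y+q(x)\gamma_\tau(x-b).
\end{equation}
\end{prop}

\subsection{Three lemmas}

Write $\lambda=(\lambda_1,\lambda')$. We say that an entire function \emph{decays} if it is $O(e^{-c|\lambda|^2})$, for some $c>0$, on every set where $\im\lambda$ is bounded. By Cauchy's estimates, this property passes to derivatives and to entire quotients by factors $\lambda_i-\lambda_j$. We call an entire function \emph{tame} if it decays, is symmetric, and is divisible by $\Delta^{2\kappa}$. For tame $f$, set
\begin{equation}\label{eq:R}
\mathcal Rf(x)=\frac N{(\kappa-1)!}\int_{\lambda'\le a}\frac{((-\partial_1)^{\kappa-1}f)(x,\lambda')}{\prod_{j\ge2}(x-\lambda_j)^\kappa}\,\dd\lambda' .
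\end{equation}
The integrand has no poles, so $\mathcal Rf$ is entire. This definition and the next lemma apply to any number $N\ge1$ of variables.

\begin{lem}\label{lem:pf}
For tame $f$ there are constants $c_k$ such that, for $x\notin(-\infty,a]$,
\[
\int_{\lambda\le a}\frac{f(\lambda)\,\dd\lambda}{\prod_i(x-\lambda_i)^\kappa}=\int_{-\infty}^a\frac{\mathcal Rf(u)}{x-u}\,\dd u+\sum_{k=1}^{\kappa-1}\frac{c_k}{(x-a)^k}.
\]
\end{lem}

\begin{proof}
Expand $\prod_i(x-\lambda_i)^{-\kappa}$ in partial fractions in $x$. The coefficients have poles of order at most $2\kappa-1$ on the diagonals, and $f$ cancels them. So the left-hand side equals $\sum_{k=1}^\kappa\int_{-\infty}^af_k(u)(x-u)^{-k}\dd u$ with decaying entire functions $f_k$. Integration by parts gives the stated form with some entire density.

To identify the density, compute the jump at a point $x<a$. The two boundary values are obtained by indenting all $N$ contours below $x$, or all of them above $x$. Move the contours across $x$ one at a time. Each move produces a residue which has no poles in the other variables. By symmetry the $N$ contributions are equal, and their sum gives \eqref{eq:R}.
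\end{proof}

The function $\rho g$ is tame by Lemma~\ref{lem:g}. We now split it into pieces that are not symmetric but keep a parity property. That property is the quasi-invariance found by Chalykh and Veselov \cite{CV}.

\begin{lem}\label{lem:split}
We have $(\rho g)(\lambda)=\int_{-\infty}^bk(\lambda;y)\,\dd y$ for a function $k$ with the following properties.
\begin{enumerate}[(a)]
\item $k=e^{-\lambda_1^2/2}\gamma_\tau(\lambda_1-y)\sum_{l,m}\lambda_1^ly^mf_{lm}(\lambda')$, where the sum is finite and each $f_{lm}$ is tame in $N-1$ variables.
\item $\partial_1^{\kappa-1}\partial_2^{\kappa-1}k=0$ on $\lambda_1=\lambda_2$.
\end{enumerate}
\end{lem}

\begin{proof}
On symmetric functions, $\Delta(T)$ acts as a differential operator whose coefficients are rational with poles on the diagonals. Iterating (F5) therefore gives
\begin{equation}\label{eq:BA}
\Delta(\mu)^{2\kappa}J(\lambda,\mu)=\sum_{\varsigma\in S_N}\Delta(\varsigma\mu)\,\xi(\lambda,\varsigma\mu),\qquad \xi(\lambda,\mu)=R(\lambda,\mu)e^{\lambda\cdot\mu},
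\end{equation}
where $R$ is a polynomial in $\lambda$, $\mu$ and $1/\Delta(\lambda)$. By (F1), $J(\cdot,\mu)$ is an eigenfunction of
\[
\sum_i\partial_i^2+2\kappa\sum_{i<j}\frac{\partial_i-\partial_j}{\lambda_i-\lambda_j}
\]
with eigenvalue $\mu\cdot\mu$. For generic $\mu$, the exponentials in \eqref{eq:BA} are linearly independent over the rational functions of $\lambda$. So $\xi(\cdot,\mu)$ satisfies the same equation, and by continuity it does so for all $\mu$.

If a nonzero meromorphic solution of this equation has order $e$ along $\lambda_i=\lambda_j$, then the leading terms give $e(e+2\kappa-1)=0$. Hence $\Delta(\lambda)^{2\kappa}R$ is a polynomial. Moreover, the solution $\xi+s_{ij}\xi$ is even in $\lambda_i-\lambda_j$, while $1-2\kappa$ is odd. So this solution has no pole along $\lambda_i=\lambda_j$.

Insert \eqref{eq:BA} in the integral that defines $g$. The $N!$ terms contribute equally. With $\mu=(y,\mu')$ we get $\rho g=\int_{-\infty}^bk\,\dd y$, where
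\[
k=c\,\Delta(\lambda)^{2\kappa}e^{-\lambda\cdot\lambda/2}\int_{\mu'\le b}\Delta(\mu)\,\xi(\lambda/\tau,\mu)\,e^{-(\lambda\cdot\lambda+\mu\cdot\mu)/2\tau}\,\dd\mu' .
\]
This is $e^{-\lambda\cdot\lambda/2}$ times the integral in $\mu'$ of a polynomial against $\prod_i\gamma_\tau(\lambda_i-\mu_i)$. So it has the form in (a), with decaying entire $f_{lm}$. By the previous paragraph,
\begin{equation}\label{eq:parity}
k+s_{ij}k\quad\text{is divisible by}\quad(\lambda_i-\lambda_j)^{2\kappa}\qquad\text{for all }i\ne j .
\end{equation}
Now replace $k$ by its average over the permutations of $\lambda'$. This preserves all of these properties. Then \eqref{eq:parity} with $i,j\ge2$ shows that the $f_{lm}$ are tame. On $\lambda_1=\lambda_2$ we have
\[
2\,\partial_1^{\kappa-1}\partial_2^{\kappa-1}k=\partial_1^{\kappa-1}\partial_2^{\kappa-1}(k+s_{12}k).
\]
This vanishes by \eqref{eq:parity}, since only $2\kappa-2$ derivatives are taken.
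\end{proof}

\begin{lem}\label{lem:tail}
For $x\ge b+1$ and real $\lambda'$, we have $g(x,\lambda')\le Ce^{C|\lambda'|}(x-b)^{-\nu-1}\gamma_\tau(x-b)$.
\end{lem}

\begin{proof}
By translation we may take $b=0$. Let $\lambda=(x,\lambda')$. By (F1), $J(\lambda/\tau,\mu)\le e^{|\lambda'||\mu|/\tau}J(xe_1/\tau,\mu)$. For $\mu\le0$,
\[
-\frac{(|\mu|-|\lambda'|)^2}{2\tau}\le C-\sqrt N\,(|\mu|-|\lambda'|)\le C+\sqrt N|\lambda'|+\sum_i\mu_i .
\]
Hence
\[
g(\lambda)\le Ce^{\sqrt N|\lambda'|}\gamma_\tau(x)\int_{\mu\le0}J(xe_1/\tau,\mu)\,e^{\sum\mu_i}\Delta(\mu)^{2\kappa}\,\dd\mu .
\]
By (F3) and (F4), the integral is a constant multiple of $(1+x/\tau)^{-\nu-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:structure}}

Let $B=\mathcal R(\rho g)$. Apply Lemma~\ref{lem:pf} to the function $A$ of \eqref{eq:AV}, and invert the transform \eqref{eq:transform}. This gives
\[
\frac{z^{n-1}e^{z^2/2}}{\Gamma(n)}F_N=\int_{-\infty}^ae^{zx}B(x)\,\dd x+e^{az}\sum_{k=1}^{\kappa-1}\frac{c_kz^{k-1}}{(k-1)!}.
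\]
The operator $(\partial_z-a)^{\kappa-1}$ annihilates the last term. We obtain \eqref{eq:structure} with
\begin{equation}\label{eq:SB}
S(x)=\sqrt{2\pi}\,\Gamma(n)\,(x-a)^{\kappa-1}e^{x^2/2}B(x).
\end{equation}

We next show that $S$ has the form \eqref{eq:S}. By Lemma~\ref{lem:split}(a),
\[
\frac N{(\kappa-1)!}\big((-\partial_1)^{\kappa-1}k\big)(x,\lambda';y)=e^{-x^2/2}\gamma_\tau(x-y)\,f_{x,y}(\lambda'),
\]
where $f_{x,y}$ is a polynomial in $x,y$ with tame coefficients. Let $x>a$. Lemma~\ref{lem:pf} in $N-1$ variables, applied to each coefficient, gives
\[
e^{x^2/2}B(x)=\int_{-\infty}^b\gamma_\tau(x-y)\bigg[\int_{-\infty}^a\frac{\mathcal Rf_{x,y}(u)}{x-u}\,\dd u+\sum_{k=1}^{\kappa-1}\frac{c_k(x,y)}{(x-a)^k}\bigg]\dd y,
\]
with polynomials $c_k(x,y)$. Here $\mathcal Rf_{x,y}(u)$ is a polynomial in $x$ and $y$, and it vanishes at $x=u$ by Lemma~\ref{lem:split}(b). So the inner integral is a polynomial in $x$ and $y$. Therefore
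\[
S(x)=\int_{-\infty}^b\gamma_\tau(x-y)P(x,y)\,\dd y
\]
with a polynomial $P$. This holds for $x>a$, and then for all $x$ by analyticity. Since $x\gamma_\tau(x-y)=(y+\tau\partial_y)\gamma_\tau(x-y)$, repeated integration by parts removes $x$ from $P$. This gives \eqref{eq:S} with some polynomials $p$ and $q$.

It remains to bound the degrees. In \eqref{eq:R} with $f=\rho g$, apply the Leibniz rule to the two factors $\prod_{j\ge2}(\lambda_1-\lambda_j)^{2\kappa}$ and $e^{-\lambda_1^2/2}g$. After division by $\prod_j(x-\lambda_j)^\kappa$, each derivative of the first factor is a polynomial of degree at most $\nu$ in $x$. For the second factor, use \eqref{eq:g} and Cauchy's estimates on a disc of radius $1/|x|$. Each of the at most $\kappa-1$ derivatives costs a factor $O(|x|)$. Using $g\le1$, Lemma~\ref{lem:tail} and \eqref{eq:SB}, we get
\[
S(x)=O\big(|x|^{\nu+2\kappa-2}\big)\quad(x\to-\infty),\qquad S(x)=O\big(x^{2\kappa-3}\gamma_\tau(x-b)\big)\quad(x\to+\infty).
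\]
If $p\ne0$, then \eqref{eq:S} gives $S(x)\sim p(x)$ as $x\to-\infty$. This bounds $\deg p$. As $x\to+\infty$, the first term of \eqref{eq:S} is $O(x^{-1}\gamma_\tau(x-b))$. This bounds $\deg q$. \qed

\section{The jump conditions and the proof of Theorem~\ref{thm:even}}\label{sec:limit}

We keep $\kappa$ a positive integer and use the variables \eqref{eq:scaling}.

\subsection{A jump problem at finite $N$}

Put $(a_1,t_1)=(a,1)$ and $(a_2,t_2)=(b,t)$. Let $e^{\theta_k^N(w)}$ be the multiple of $z^{-\nu}\gamma_{t_k}(z-a_k)$ that equals $1$ at $w=0$. Let $\Gamma_3^N$ be the circle
\[
1-\epsilon w=(1-\epsilon)e^{-\ii\epsilon s},\qquad|s|\le\pi/\epsilon .
\]
It passes upward through $w=1$, and its $+$ side is the exterior. Its center $w=1/\epsilon$ corresponds to $z=0$. We call \eqref{eq:inteq}, with $\theta_k^N$ and $\Gamma_3^N$ in place of $\theta_k$ and $\Gamma_3$, the \emph{$N$-th problem}.

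\begin{lem}\label{lem:row}
The $N$-th problem has a solution $\phi^N$ with polynomial part $\pi^N=(0,\pi^N_2,\pi^N_3)$, where $\deg\pi_2^N\le\beta-3$ and $\deg\pi_3^N\le\beta-2$, such that
\begin{align}
\phi_3^N(w)&=(1-\epsilon w)^{\kappa-1}(-D_1^N)^{\kappa-1}F_N\qquad\text{inside }\Gamma_3^N,\label{eq:inside}\\
\phi_3^N(1/\epsilon)&=\epsilon^{\kappa-1}\frac{(n-1)!}{\nu!}\,F_N|_{z=0}.\label{eq:center}
\end{align}
\end{lem}

\begin{proof}
With $S$ and $p$ from Proposition~\ref{prop:structure}, define the entire functions
\[
h_1=\int_{-\infty}^a\gamma_1(z-x)S(x)\,\dd x,\qquad h_2=\int_\R\gamma_1(z-x)S(x)\,\dd x,\qquad h_3=\int_\R\gamma_t(z-y)p(y)\,\dd y .
\]
By \eqref{eq:S},
\[
h_2=\int_{-\infty}^b\gamma_t(z-y)p(y)\,\dd y+\hat q(z)\gamma_t(z-b),
\]
where $\hat q$ is a polynomial of the same degree as $q$. Define $\psi$ from $h_1,h_2,h_3$ by the table \eqref{eq:table}, with $\Gamma_3^N$ in place of $\Gamma_3$. Set
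\[
\phi^N=\epsilon^{\kappa-1}z^{-\nu}\,\psi\,\diag\big(e^{-\theta_1^N},e^{-\theta_2^N},1\big).
\]
This row has the required jumps. We check that it has no other singularities and find its growth. Note that $\re z$ increases as $w$ moves to the left.

The entry $\phi_1^N$ is a constant multiple of $\psi_1/\gamma_1(z-a)$. Up to a constant, it is the integral of
\[
e^{(z-a)(x-a)-(x-a)^2/2}S(x)
\]
over $x<a$ when $w$ is to the left of $\Gamma_1$, and minus the integral over $x>a$ when $w$ is to the right. One integration by parts shows that it is $O(1/|z|)$ uniformly. In the same way, $\phi_2^N$ is a constant multiple of $\hat q(z)+O(1/|z|)$.

The function $h_3$ is a polynomial of the same degree as $p$, so $\phi_3^N=O(|z|^{2\kappa-2})$ at infinity. By \eqref{eq:structure}, $h_1$ vanishes at $z=0$ to order at least $n-\kappa=\nu$. So $\phi_3^N$ is analytic inside the circle.

By Liouville's theorem, each $\phi_k^N$ is a polynomial of the stated degree plus the Cauchy integral of its jump. Finally, \eqref{eq:structure} says that $h_1=z^{n-1}X_1^{\kappa-1}F_N$. This gives \eqref{eq:inside} and \eqref{eq:center}.
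\end{proof}

\begin{lem}\label{lem:conv}
Fix a polynomial row $\pi$ and a compact subset of $\PP$. For large $N$, the $N$-th problem has a unique solution $\phi^N[\pi]$. Uniformly on the compact set, $\phi_3^N[\pi]\to\phi_3[\pi]$ locally uniformly in $w\in(1,\infty)$, and $\phi_3^N[\pi]-\pi_3$ is bounded at $w=1/\epsilon$.
\end{lem}

\begin{proof}
Let $\zeta_k=z/\sqrt{\nu t_k}$ and $\ell(\zeta)=2\zeta-\zeta^2/2-\log\zeta-3/2$. Then $\ell(1-u)=u^3/3+O(u^4)$. Up to a bounded additive constant,
\[
\theta_k^N=\nu\,\ell(\zeta_k)+\epsilon^{-1}x_k(\zeta_k-1).
\]
It follows that $\theta_k^N\to\theta_k$ locally uniformly. The difference $\theta_2^N-\theta_1^N$ is a quadratic polynomial in $w$, and its coefficients converge. We also have
\begin{align*}
\re\ell(\varrho e^{\ii\varphi})-\ell(\varrho)&=-\varrho(1-\cos\varphi)\big(2-\varrho(1+\cos\varphi)\big)\le-2\varrho(1-\varrho)(1-\cos\varphi), && 0<\varrho<1,\\
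\ell(\varrho)-\re\ell(\varrho+\ii v)&=-\frac{v^2}2+\frac12\log\Big(1+\frac{v^2}{\varrho^2}\Big)\le-\frac{v^2}2\Big(1-\frac1{\varrho^2}\Big), && \varrho>1.
\end{align*}
For large $N$, we have $\epsilon\le1-|\zeta_k|\le C\epsilon$ on $\Gamma_3^N$, and $\epsilon/2\le\re\zeta_2-1\le C\epsilon$ on $\Gamma_2$. Parametrize the lines by $s=\im w$ and the circle as above. Since $\nu\epsilon^3=1$, the four exponentials of the $N$-th problem are bounded by $Ce^{-cs^2}$ on their contours, uniformly in $N$.

Extend all kernels by zero outside the parameter range of the circle. The operator $\sH_N$ of the $N$-th problem then acts on $L^2(\R)^3$. Distinct contours are at distance at least $1$, and $c|s|\le|w(s)|\le C(1+|s|)$ on each of them. So the kernel of $\sH_N$ is bounded by $Ce^{-cs^2}/(1+|s'|)$, and it converges pointwise to the kernel of $\sH$.

By dominated convergence, $\sH_N\to\sH$ in the Hilbert-Schmidt norm, and the right-hand sides converge in $L^2$. Since $1-\sH$ is invertible, so is $1-\sH_N$ for large $N$, and the densities converge in $L^2$. The claims follow from the Cauchy-Schwarz inequality.
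\end{proof}

\subsection{Proof of Theorem~\ref{thm:even} and Corollary~\ref{cor:ODE}}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Let $F_N\to F$ along a subsequence. Let $\pi^{(j)}$ be the monomial basis of the space of rows allowed in Lemma~\ref{lem:row}, and write $\pi^N=\sum_jc_j^N\pi^{(j)}$.

Fix a point of $\PP$. By \eqref{eq:rpi} and Lemma~\ref{lem:inj}, the functions $\phi_3[\pi^{(j)}]$ are linearly independent on $(2,3)$. Choose test functions $\varphi_i\in C_c^\infty(2,3)$ such that the square matrix $\big(\int\varphi_i\,\phi_3[\pi^{(j)}]\,\dd w\big)$ is invertible near the point. By Lemma~\ref{lem:conv} and \eqref{eq:inside}, for large $N$,
\[
\sum_jc_j^N\int\varphi_i\,\phi_3^N[\pi^{(j)}]\,\dd w=\int\varphi_i\,(1-\epsilon w)^{\kappa-1}(-D_1^N)^{\kappa-1}F_N\,\dd w .
\]
The matrix on the left converges uniformly to an invertible one. On the right, move the derivatives to the test function. Since $0\le F_N\le1$, the right-hand side is bounded, and it converges weak-$*$ in the parameters. Hence $\pi^N$ is locally bounded on $\PP$ and converges weak-$*$ to a row $\pi$. Passing to the limit in \eqref{eq:inside} and using \eqref{eq:rpi}, we get
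\begin{equation}\label{eq:limitrow}
(-D_1)^{\kappa-1}F=\phi_3[\pi]=(r\Psi)_3\qquad\text{for }w>1 .
\end{equation}
Here $r$ has the form \eqref{eq:r}, and $f$ is the coefficient of $w^{\beta-2}$ in $\pi_3$.

To identify $f$, multiply \eqref{eq:center} by $\epsilon^{\beta-2}$. Since $(n-1)!/\nu!\sim\epsilon^{-3(\kappa-1)}$, the right-hand side tends to $\FF$. On the left we have $\phi_3^N=\pi_3^N+C_3m_3^N$, with $\pi^N_3$ bounded and $m_3^N$ bounded in $L^2$. At the center of the circle, the Cauchy-Schwarz inequality gives $C_3m_3^N=O(\epsilon^{1/2})$. So the left-hand side is the coefficient of $w^{\beta-2}$ in $\pi_3^N$, up to $o(1)$. Thus $f=\FF$ almost everywhere.

It remains to derive \eqref{eq:main}. We have $[D_1,w]=[\partial_{x_1},D_1]=1$, $\ [D_1,D_2]=-2\sigma$ and $\partial_w=D_1+w^2-x_1$. Therefore
\begin{align*}
D_1^{\kappa-1}\partial_{x_1}&=\partial_{x_1}D_1^{\kappa-1}-(\kappa-1)D_1^{\kappa-2},\\
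D_1^\kappa\partial_w&=\partial_wD_1^\kappa+2\kappa wD_1^{\kappa-1}+\kappa(\kappa-1)D_1^{\kappa-2},\\
D_1^\kappa D_2&=D_2D_1^\kappa-2\kappa\sigma D_1^{\kappa-1}.
\end{align*}
Put $\tilde F=D_1^{\kappa-1}F$ and $\tilde G=D_1^\kappa G$, and apply $D_1^{\kappa-1}$ to \eqref{eq:I} and \eqref{eq:II}. The terms $D_1^{\kappa-2}F$ cancel in the first equation, and the terms $D_1^{\kappa-1}G$ cancel in the second. We are left with
\[
\tilde G=\big(\kappa\,\partial_{x_1}+\partial_wD_1+2\kappa w\big)\tilde F,\qquad
D_2\tilde G=\kappa\big(2\sigma\partial_\sigma-D_1\partial_{x_2}\big)\tilde F .
\]
Eliminating $\tilde G$ gives $\mathcal L\tilde F=0$, with $\mathcal L$ as in \eqref{eq:L}.

By \eqref{eq:limitrow} and \eqref{eq:dress}, $(r^\sharp\Psi)_3=0$ for $w>1$. The coefficients of the polynomial row $r^\sharp$ are distributions on $\PP$. By Lemma~\ref{lem:inj}, pairing with suitable test functions in $w$ gives a linear system for these coefficients with a smooth, locally invertible matrix. Hence $r^\sharp=0$, which is \eqref{eq:main}. By Theorem~\ref{thm:rank}, $r$ is real analytic. Since $\FF$ is continuous, $f=\FF$ everywhere.
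\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ODE}]
Analyticity is part of Theorem~\ref{thm:even}. Restrict \eqref{eq:Pfaff} to a short piece of the segment. Consider the field generated by the restrictions of $x_1,x_2,\sigma$ and of the entries of $\Phi_1$ and its derivatives. Over this field, all derivatives of $\FF$ along the segment lie in the span of the finitely many entries of $u$. They are therefore linearly dependent. After clearing denominators, the relation extends to the whole segment by analyticity.
\end{proof}

\end{document}
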